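\documentclass[preprint,sort&compress,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\journal{\quad}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\ep}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newdefinition{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\begin{frontmatter}
\title{Nonlinear Tearing Instability and Rutherford's Law for\\
Incompressible Resistive Magnetohydrodynamic Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the nonlinear growth of the tearing instability of a symmetric current sheet in the two-dimensional incompressible magnetohydrodynamic (MHD) equations with small resistivity $\eta$. The viscosity $\nu$ is at least a fixed multiple of $\eta$. For an open cone of initial perturbations, the amplitude first grows exponentially at a rate comparable to $\eta^{5/6}\nu^{-1/6}$, and afterwards is comparable to $(\eta t)^2$, until it reaches a size independent of $\eta$ and $\nu$. No small perturbation can outgrow this algebraic law. Near the threshold of instability we also identify the coefficient: the width of the magnetic island is asymptotic to $\Delta'\eta t/c_R$, where $\Delta'$ is the tearing index and $c_R$ is an explicit integral, numerically $0.82$. This justifies the law predicted by Rutherford in 1973. The proof rests on variational inequalities between the released energy, the dissipation and the reconnected flux.
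\end{abstract}

\begin{keyword}
Resistive MHD flows, tearing instability, magnetic islands, Rutherford regime, variational method.
\MSC[2020] 35Q35\sep 76E25\sep 76W05.
\end{keyword}
\end{frontmatter}

\section{Introduction}

The subject of this article is the nonlinear instability of a current sheet governed by the two-dimensional incompressible, viscous and resistive magnetohydrodynamic (MHD) equations
\begin{equation}\label{mhd}
\left\{\begin{array}{l}
u_t+u\cdot\nabla u+\nabla p=\nu\Delta u-\Delta\psi\nabla\psi,\\[1mm]
\psi_t+u\cdot\nabla\psi=\eta(\Delta\psi-S),\\[1mm]
\operatorname{div}u=0.
\end{array}\right.
\end{equation}
The unknowns are the velocity $u$, the pressure $p$ and the flux function $\psi$. The magnetic field is $B=(\psi_y,-\psi_x)$, so its field lines are the level curves of $\psi$. The constants $\nu>0$ and $\eta>0$ are the viscosity and the resistivity, and $\eta S$ is an applied electric field, which may vanish.

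We work in the channel $\Omega:=\mathbb T\times(-1,1)$, where $\mathbb T:=\mathbb R/2\pi L\mathbb Z$, and write $\tau:=\eta t$ for the resistive time. A current sheet is a solution with $u=0$ and $\psi=\bar\psi(\tau,y)$, so that $\bar\psi_\tau=\bar\psi_{yy}-S(\tau,y)$. Both steady sheets and freely diffusing sheets are allowed. We assume that $\bar\psi$ is smooth on $[0,\tau_0]\times[-1,1]$ and that $\bar B:=\bar\psi_y$ satisfies
\begin{equation}\label{sheet}
\bar B(\tau,-y)=-\bar B(\tau,y),\qquad \inf_{\tau,\ y\neq0}\ \bar B(\tau,y)/y>0.
\end{equation}
Thus the field reverses on the neutral line $y=0$. The perturbation $\varphi:=\psi-\bar\psi$ solves
\begin{equation}\label{ind}
\varphi_t+\bar Bu_2+u\cdot\nabla\varphi=\eta\Delta\varphi,
\end{equation}
and we prescribe
\begin{equation}\label{bc}
(u,\varphi)|_{y=\pm1}=0,\qquad (u,\varphi)|_{t=0}=(u^{\rm in},\varphi^{\rm in})\in L^2_\sigma(\Omega)\times H_0^1(\Omega).
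\end{equation}
By the classical two-dimensional theory (see \cite{ST}; the sheet adds only linear terms with smooth coefficients), there is a unique solution with $(u,\nabla\varphi)\in C_tL^2\cap L^2_tH^1$ for $0\le\tau\le\tau_0$, and it is smooth for $t>0$.

The linear stability of the sheet is decided by an ordinary differential equation. Put $V:=\bar B_{yy}/\bar B$, which is smooth and even. For $k\in\mathbb R$, let $h_k$ be the even function with
\begin{equation}\label{outer}
h_k''=(k^2+V)h_k\ \text{ on }(0,1),\qquad h_k(0)=1,\quad h_k(1)=0,
\end{equation}
and define the tearing index $\Delta'(k):=h_k'(0+)-h_k'(0-)$. In this section $V$, $h_k$ and $\Delta'$ are evaluated at $\tau=0$. The function $\Delta'$ decreases strictly to $-\infty$ as $|k|$ increases. We exclude a discrete set of periods by assuming that
\begin{equation}\label{nondeg}
\Delta'(k)\neq0\quad\text{for all }k\in L^{-1}\mathbb Z\setminus\{0\},
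\end{equation}
and we let $\U$ be the finite set of those $k\in L^{-1}\mathbb Z\setminus\{0\}$ for which $\Delta'(k)>0$.

Furth, Killeen and Rosenbluth \cite{FKR} found in 1963 that a small resistivity destabilizes the modes in $\U$. The field lines reconnect in a thin layer around $y=0$ and form magnetic islands. When $\nu\gtrsim\eta$, the width of the layer and the growth rate are predicted \cite{BS,Por} to be of order
\begin{equation}\label{scales}
\ell:=(\eta\nu)^{1/6}\quad\text{and}\quad\gamma:=\eta/\ell=\eta^{5/6}\nu^{-1/6}.
\end{equation}
In 1973 Rutherford \cite{Ruth} argued that the exponential growth ends as soon as the island is wider than this layer. From then on, if only the fundamental harmonic is retained, the island width $W$ should obey
\begin{equation}\label{ruth}
c_R\frac{\dd W}{\dd t}=\eta\Delta'.
\end{equation}
To define the constant, let $H:=\sy^2/2+\cos\sx$ on $(\mathbb R/2\pi\mathbb Z)\times\mathbb R$, and let $m(H)$ be the time average of $\cos\sx$ along the orbits of the Hamiltonian $H$. Then
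\begin{equation}\label{cR}
c_R:=\iint m(H)^2\,\frac{\dd\sx}{2\pi}\dd\sy .
\end{equation}
Its numerical value is $0.8227$, see \cite{Fitz}. Equation \eqref{ruth} underlies the modelling of magnetic islands in fusion plasmas. Its derivations and refinements \cite{Ruth,WMRW,EO} use matched asymptotic expansions, and as far as we know it has not been proved for solutions of \eqref{mhd}, even up to constants. Our purpose is to give a proof.

We normalize $\dd x$ so that $\mathbb T$ has measure one. We denote by $\|\cdot\|$ the norm of $L^2(\Omega)$, by $|\cdot|_p$ that of $L^p(\mathbb T)$, and by $z_k:=\int ze^{-\ii kx}\dd x$ the Fourier coefficients of $z$. The amplitude, the flux on the neutral line, and the size of its unstable part are
\[
a(t):=\big(\|u\|^2+\|\nabla\varphi\|^2\big)^{1/2},\qquad
\Psi:=\varphi|_{y=0},\qquad
R(t):=\Big(\sum_{k\in\U}|\Psi_k|^2\Big)^{1/2}.
\]
We set $\delta:=a(0)$. The first theorem gives the order of growth.

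\begin{thm}\label{thm1}
Assume \eqref{sheet} and \eqref{nondeg}. There is $K_*>0$, depending only on $\bar\psi$ and $L$, with the following property. Given $P,\alpha>0$, there are positive constants $c$, $C$, $\tau_*$ and $\iota$, depending only on $\bar\psi$, $L$, $P$ and $\alpha$, such that the statements below hold whenever
\[
\nu\ge P\eta,\qquad \ell\le\iota,\qquad 0<\delta\le\iota,\qquad 0<\eta t\le\tau_*.
\]
\begin{enumerate}
\item[(1)] Every solution satisfies
\begin{equation}\label{upper}
a(t)\le C(\delta+\eta^2t^2).
\end{equation}
If $\delta\le\ell^4$, then also $a(t)\le C\delta e^{C\gamma t}$. If $\U$ is empty, then $a(t)\le C\delta$.
\item[(2)] Suppose that
\begin{equation}\label{cone}
\|u^{\rm in}\|^2+\int_\Omega\big(|\nabla\varphi^{\rm in}|^2+V|\varphi^{\rm in}|^2\big)+K_*\Big\|\int\varphi^{\rm in}\dd x\Big\|^2\le-\alpha\delta^2.
\end{equation}
Then $ca(t)\le R(t)\le Ca(t)$ and
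\begin{equation}\label{lower}
a(t)\ge c\min\big\{\delta e^{c\gamma t},\ \delta+\eta^2t^2\big\}.
\end{equation}
\item[(3)] Under \eqref{cone} there is a magnetic island of width at least $c\sqrt{a(t)}$ and flux at least $ca(t)$. More precisely, for some level $\psi_*$, the set $\{\psi\le\psi_*\}$ misses the walls and a line $x=x_1$, while $\psi\le\psi_*-ca(t)$ on a vertical segment of length $c\sqrt{a(t)}$.
\end{enumerate}
\end{thm}

The single-harmonic approximation behind \eqref{ruth} is appropriate near the threshold of instability, and there we obtain the exact coefficient. Suppose that $\Delta'(0)>0$, and let $k_c>0$ be the zero of $\Delta'$. For $k_c^{-1}<L<2k_c^{-1}$ we have $\U=\{\pm1/L\}$. We put
\[
\Delta_1':=\Delta'(1/L),\quad \beta:=\bar B_y(0,0),\quad s(t):=2|\Psi_{1/L}(t)|,\quad W(t):=4\sqrt{s(t)/\beta}.
\]
This is the customary island width, namely the full width of the separatrix of $\beta y^2/2+s\cos(x/L)$.

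\begin{thm}\label{thm2}
Assume \eqref{sheet} and $\Delta'(0)>0$, and let $P,\ep>0$. If $L>k_c^{-1}$ is close enough to $k_c^{-1}$, then for every $\alpha>0$ there is $\sigma>0$ such that every solution with $\nu\ge P\eta$, $\delta>0$ and \eqref{cone} satisfies
\begin{equation}\label{law}
\big|c_RW(t)-\Delta_1'\eta t\big|\le\ep\Delta_1'\eta t
\end{equation}
at all times for which
\begin{equation}\label{range}
\sigma^{-1}\big(\ell|\ln\delta|+\sqrt\delta\big)\le\eta t\le\sigma .
\end{equation}
\end{thm}

\begin{rem}
Under \eqref{cone}, Theorem \ref{thm1} gives $c\eta t\le\sqrt{a(t)}\le C\eta t$ as soon as $\eta t\ge C(\ell|\ln\delta|+\sqrt\delta)$. The size of the perturbation then no longer depends on $\delta$ or $\nu$. In particular, initial data as small as $e^{-c\tau_*/\ell}$ reach an amplitude $c\tau_*^2$ that is independent of $\eta$ and $\nu$.
\end{rem}

\begin{rem}
The data satisfying \eqref{cone} for some $\alpha>0$ form an open cone in the energy space. By \eqref{split} below it contains $(0,h_k(y)\cos kx)$ for each $k\in\U$, and hence also smooth compactly supported data. No symmetry is imposed on the perturbation. The Harris sheet $\bar B=\tanh(y/d)$ has $\Delta'(0)=2d^{-2}(1-d\coth d^{-1})$, which is positive for $d\le1/2$. The freely diffusing sheet $\bar B=e^{-q^2\tau}\sin qy$ with $\pi/2<q<\pi$ has $k_c^2=q^2-\pi^2/4$.
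\end{rem}

\begin{rem}
The proof of \eqref{upper} works for every $\nu>0$. The lower bounds use $\nu\ge P\eta$, so the inviscid rate $\eta^{3/5}$ of \cite{FKR} is not covered. We do not treat asymmetric sheets, three-dimensional perturbations, or the final saturation of the island.
\end{rem}

Our approach bears some resemblance to the treatment of the magnetic Rayleigh--Taylor problem by F.~Jiang, S.~Jiang and W.~Wang \cite{JJW}, which builds on \cite{GT,GS}. There the sharp growth rate is expressed as a variational inequality between potential energy and dissipation. This inequality is inserted into an energy identity, in place of Duhamel's formula, and the solution is followed up to an escape time. In the present problem the linear mode ceases to describe the solution at the very small amplitude $\ell^2$. We prove energy--dissipation inequalities for the nonlinear solution itself, with a rate $\eta/(\ell+\sqrt a)$ that depends on the amplitude.

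The argument has four parts. (i) Section \ref{sec2} characterizes $\Delta'$ and $c_R$ variationally. (ii) Section \ref{sec3} introduces a released energy, whose derivative is essentially the dissipation, and bounds the dissipation from below by the flux $\Psi$. This is the main difficulty, because Alfv\'en waves move the neutral line and only an $L^2$ bound on the current is available. We let the test functions move with the neutral line, and average each Fourier mode over its own time scale. (iii) Section \ref{sec4} combines this bound with an estimate for the negative part of $\psi$ to prove Theorem \ref{thm1}. (iv) Section \ref{sec5} optimizes the test functions and proves Theorem \ref{thm2}.

Some further work should be mentioned. Energy principles for linear resistive instabilities go back to Barston \cite{Bar} and Tasso \cite{Tas}, and the interpretation of $\Delta'$ as available magnetic energy is discussed in \cite{AKW,BS}. Our functional is of energy--Casimir type \cite{HMRW}. The use of two matching inequalities in Section \ref{sec5} is modelled on the scheme of Sandier and Serfaty \cite{SS} for gradient flows. At fixed $\eta$ and $\nu$, parabolic arguments such as those of \cite{FPS} turn a growing mode into nonlinear instability, with an escape amplitude that depends on the parameters. Caro, Ciampa and Luc\`a \cite{CCL} constructed resistive solutions whose field lines change topology, and Zhai, Zhang and Zhao \cite{ZZZ} studied island generation in the linearized ideal equations. Recently, nonlinear instability on logarithmic time scales was obtained by Choi \cite{Choi} for inertial MHD and by Bian \cite{Bian} for ideal plasma columns.

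\section{Variational problems for the outer and inner regions}\label{sec2}

From now on $c$ and $C$ denote positive constants that do not depend on $\eta$, $\nu$ or the solution. Subtracting a function of time from both $\psi$ and $\bar\psi$ changes neither \eqref{ind} nor the momentum equation. Hence we assume $\bar\psi(\tau,0)=0$, so that
\begin{equation}\label{psibar}
cy^2\le\bar\psi\le Cy^2,\qquad|\bar\psi_\tau|\le C\bar\psi,\qquad
\psi_t+u\cdot\nabla\psi=\eta(\Delta\varphi+\bar\psi_\tau).
\end{equation}
We fix a smooth function $\chi$ with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

\subsection{The tearing index}

For $v\in H_0^1(-1,1)$ and $\tau\in[0,\tau_0]$, set
\[
q_k(v):=\int_{-1}^1\big(|v'|^2+(k^2+V)|v|^2\big)\dd y.
\]

\begin{lem}\label{lemouter}
Problem \eqref{outer} has a unique solution, and the following hold uniformly in $\tau$.
\begin{enumerate}
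\item[(1)] If $v(0)=0$, then $q_k(v)\ge c(\|v'\|^2+k^2\|v\|^2)$. For general $v$,
\begin{equation}\label{split}
q_k(v)=q_k\big(v-v(0)h_k\big)-\Delta'(k)|v(0)|^2.
\end{equation}
\item[(2)] $\Delta'$ is continuous in $(\tau,k)$ and strictly decreasing in $|k|$. For large $|k|$, $c|k|\le-\Delta'(k)\le C|k|$.
\item[(3)] $|y|^j|h_k^{(j)}(y)|\le C$ for $y\ne0$, $0\le j\le3$ and all $k$.
\end{enumerate}
\end{lem}

\begin{proof}
For $v\in C_c^\infty(0,1)$, integration by parts gives $q_0(v)=\int\bar B^2|(v/\bar B)'|^2\ge0$. Zero is not a Dirichlet eigenvalue of $-\partial_y^2+V$ on $(0,1)$: an eigenfunction would be a multiple of $\bar B$, which does not vanish at $y=1$. Hence $q_0$ is coercive on $H_0^1(0,1)$, and likewise on $H_0^1(-1,0)$. This gives the first assertion of (1), and the existence, uniqueness and continuous dependence of $h_k$.

Another integration by parts shows that $h_k$ is $q_k$-orthogonal to the functions vanishing at $0$, and that $q_k(h_k)=-\Delta'(k)$. This proves \eqref{split}, and shows that
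\[
-\Delta'(k)=\min\{q_k(v):v(0)=1\}.
\]
Monotonicity follows. The bounds for large $|k|$ follow from $|v(0)|^2\le\|v\|\|v'\|$ and from the trial function $(1-|ky|)_+$.

If $k^2+V\ge k^2/4$, the maximum principle gives $0\le h_k\le e^{-|ky|/2}$. Using the equation and interpolating on intervals of length comparable to $|k|^{-1}$, we obtain $|h_k^{(j)}|\le C|k|^je^{-|ky|/2}$ for large $|k|$. For bounded $k$, assertion (3) follows by compactness.
\end{proof}

\subsection{Rutherford's constant}

Let $\|\cdot\|_*$ be the $L^2$ norm for the measure $\dd\sx\dd\sy/2\pi$. The Hamiltonian vector field of $H$ is $\mathsf X:=\sy\partial_\sx+\sin\sx\,\partial_\sy$. Put $\varpi_0:=\chi(|\sy|)\sy^{-1}\sin\sx$.

\begin{lem}\label{leminner}
We have $0<c_R<\infty$. For every $\ep>0$ there exist a smooth compactly supported function $\varpi(\sx,\sy)$ and a function $G\in C_c^\infty(\mathbb R)$ such that
\begin{align}
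&\|\cos\sx-\mathsf X(\varpi_0+\varpi)\|_*\le(1+\ep)\sqrt{c_R},\label{inf}\\
&\|G'(H)\|_*=1,\qquad\iint G'(H)\cos\sx\,\frac{\dd\sx}{2\pi}\dd\sy\ge(1-\ep)\sqrt{c_R}.\label{sup}
\end{align}
\end{lem}

\begin{proof}
The function $r_0:=\cos\sx-\mathsf X\varpi_0$ is $O((1+|\sy|)^{-2})$, and so is square integrable. Almost every orbit of $\mathsf X$ is periodic, and the orbit average of $r_0$ is $m(H)$. Since averaging is an orthogonal projection, $c_R$ is finite. It is positive because $m(H)\to-1$ as $H\to-1$.

Let $r_1$ be smooth, compactly supported and close to $r_0$ in $L^2$. The function
\[
\varpi:=-\frac1T\int_0^T(T-t)\,r_1\circ e^{t\mathsf X}\dd t
\]
has compact support, because $H$ is proper. It satisfies $r_1-\mathsf X\varpi=T^{-1}\int_0^Tr_1\circ e^{t\mathsf X}\dd t$. The mean ergodic theorem now gives \eqref{inf} for large $T$.

The functions $G'(H)$ with $G\in C_c^\infty(\mathbb R)$ are dense among the square integrable functions of $H$. (The constraint $\int G'=0$ can be met on $(-\infty,-1)$.) In \eqref{sup} we may replace $\cos\sx$ by $m(H)$, so it suffices to approximate $m(H)/\sqrt{c_R}$.
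\end{proof}

\section{Energy and dissipation estimates for the nonlinear problem}\label{sec3}

We write $b:=(\varphi_y,-\varphi_x)$ and $\omega:=\partial_yu_1-\partial_xu_2$, and define the dissipation by
\[
D:=\nu\|\nabla u\|^2+\eta\|\Delta\varphi\|^2.
\]
We shall use the standard trace inequalities, valid for $z\in H^1(\Omega)$ and all $y,y'$:
\begin{equation}\label{trace}
\begin{gathered}
|z(\cdot,y)|_2\le C\|z\|^{1/2}\|z\|_{H^1}^{1/2},\qquad
|z(\cdot,y)|_4\le C\|z\|^{1/4}\|z\|_{H^1}^{3/4},\\
|z(\cdot,y)-z(\cdot,y')|_2\le|y-y'|^{1/2}\|z_y\|,\qquad
\|z(\cdot,y)\|_{H^{1/2}(\mathbb T)}\le C\|z\|_{H^1}.
\end{gathered}
\end{equation}

\subsection{The released energy}

By \eqref{sheet}, $\operatorname{sgn}(y)\bar\psi^{1/2}$ is a smooth odd coordinate on $[-1,1]$. A smooth even function of a variable is a smooth function of its square \cite{Whi}, also in the presence of parameters. Hence each smooth even function of $y$ is a smooth function of $(\tau,\bar\psi)$. In particular $\bar\psi_{yy}=f(\tau,\bar\psi)$, where $f$ is smooth and compactly supported in its second argument. We suppress $\tau$ from the notation. Then $f'(\bar\psi)=V$, and
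\begin{equation}\label{gdef}
g:=\Delta\psi-f(\psi)=\Delta\varphi+O(|\varphi|)=\Delta\varphi-V\varphi+O(\varphi^2).
\end{equation}
Up to a gradient, the Lorentz force equals $-g\nabla\psi$. Consequently
\begin{equation}\label{vort}
\omega_t+u\cdot\nabla\omega=B\cdot\nabla g+\nu\Delta\omega.
\end{equation}

Let $e(y)\ge0$ be smooth and even, with integral one and support in $|y|<r_*<1$. Choose smooth functions $F$ and $F_1$, with compactly supported derivatives, such that $F'=f$ and $F_1'(\bar\psi)=e$. We define
\begin{gather*}
Z:=\int_\Omega\big(F_1(\psi)-F_1(\bar\psi)\big),\\
\E:=-\frac{a^2}2-\int_\Omega\big(F(\psi)-F(\bar\psi)-f(\bar\psi)\varphi\big)-KZ^2.
\end{gather*}
The last term compensates for the $x$-independent mode, which can lower the energy but is almost frozen. We also set $\varphi^\U:=\sum_{k\in\U}\Psi_kh_ke^{\ii kx}$ and $z_-:=\max\{-z,0\}$.

\begin{lem}\label{lemenergy}
One can choose $K$, $r_*$, $a_*\in(0,1)$ and $\tau_*>0$ so that, whenever $a\le a_*$ and $\tau\le\tau_*$,
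\begin{align}
&|\E|\le Ca^2,\qquad|\E'-D|\le C\eta a^2,\label{E1}\\
&\E+c\|u\|^2+c\|\nabla(\varphi-\varphi^\U)\|^2\le\frac12\sum_{k\in\U}\Delta'(k)|\Psi_k|^2+Ca^3,\label{E2}\\
&\E+ca^2\le C\min\big\{R^2,\ |\Psi_-|_2^2\big\}.\label{E3}
\end{align}
With $K_*:=2K\|e\|^2$, condition \eqref{cone} implies $\E(0)\ge\alpha\delta^2/4$ for small $\delta$.
\end{lem}

\begin{proof}
The explicit dependence on $\tau$ contributes $O(\eta a^2)$ to the derivative of the integral in $\E$, and $O(\eta a)$ to $Z'$. The work $-\int g\,u\cdot\nabla\psi$ of the Lorentz force cancels the transport term coming from \eqref{ind}. Therefore
\[
(\E+KZ^2)'=\nu\|\nabla u\|^2+\eta\int_\Omega g\Delta\varphi+O(\eta a^2)=D+O(\eta a^2),
\]
where we integrated $\int(f(\psi)-f(\bar\psi))\Delta\varphi$ by parts. Similarly,
\[
Z'=\eta\int_\Omega F_1'(\psi)\Delta\varphi+O(\eta a)=O(\eta a),
\]
because $F_1'(\psi)=e=0$ on the walls. This proves \eqref{E1}.

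By Taylor's formula and Sobolev's inequality,
\begin{equation}\label{expand}
-\E=\frac12\|u\|^2+\frac12\sum_kq_k(\varphi_k)+K\Big(\int e\varphi_0\dd y\Big)^2+O(a^3),
\end{equation}
which gives the last assertion of the lemma. Take $\tau_*$ so small that no $\Delta'(k)$ with $k\ne0$ vanishes for $\tau\le\tau_*$. By Lemma \ref{lemouter}, the forms $q_k$ with $k\notin\U\cup\{0\}$ are uniformly coercive. For $k\in\U$ we use \eqref{split}. For $k=0$ we have
\[
\tfrac12q_0(\varphi_0)\ge c_0\|\varphi_0'\|^2-C_0\Psi_0^2,\qquad
\Big(\int e\varphi_0\dd y\Big)^2\ge\tfrac12\Psi_0^2-r_*\|\varphi_0'\|^2.
\]
If $K\ge4C_0$ and $Kr_*\le c_0/2$, we obtain \eqref{E2} with the additional term $K\Psi_0^2/4$ on the left.

Finally, $|\Psi_k|\le|\Psi|_1=2|\Psi_-|_1+\Psi_0$. Hence the sum in \eqref{E2} is at most $C_1(|\Psi_-|_2^2+\Psi_0^2)$, and so is $\|\nabla\varphi^\U\|^2$, with $C_1$ independent of $K$. Both are also at most $CR^2$. Choosing first $K$ large, then $r_*$ small, and then $a_*$ small, we arrive at \eqref{E3}.
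\end{proof}

\subsection{Estimate of the force balance}

In the rest of this section $\nu\ge P\eta$. We put $Y:=(D/\eta)^{1/2}$, and consider a time interval $I$ and a width $w$ such that
\begin{equation}\label{window}
\ell\le w\le\min\{1/8,L\},\qquad a\le w^2\ \text{ on }I.
\end{equation}
Then
\begin{equation}\label{Y}
a+\|u\|_{H^1}+\|\varphi\|_{H^2}+\|g\|\le CY,\qquad\nu\|\omega\|\le C\ell^3Y,\qquad\eta\le Cw^3.
\end{equation}
Write $d(y):=w+|y|$. For $0<\kappa\le1/w$, we call a smooth function $\zeta(x,y)$ \emph{$\kappa$-admissible} if it vanishes near the walls and
\[
|\partial_x^i\zeta|\le\kappa^id^{-1},\qquad|\partial_x^i\partial_y^{j+1}\zeta|\le\kappa^iw^{-j}d^{-2}\qquad(0\le i,j\le2).
\]
Note that $\|d^{-1}\|\le Cw^{-1/2}$, $\|d^{-3/2}\|\le Cw^{-1}$ and $\|d^{-2}\|\le Cw^{-3/2}$.

\begin{lem}\label{lemforce}
Assume \eqref{window}, and let $\zeta$ be $\kappa$-admissible. There is a function $M(t)$ on $I$ such that $|M-\int_\Omega\omega\zeta|\le CY$ and
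\begin{equation}\label{force}
\Big|M'+\int_\Omega g\,(\bar B\zeta_x+b_2\zeta_y)\Big|\le C\big(\kappa w+\ell^3w^{-5/2}\big)Y+Cw^{-1}Y^2.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: The displacement of the neutral line.} Let $\Pi$ be the projection onto the frequencies $|k|\le1/w$. Define
\[
\varkappa:=\frac{\operatorname{sgn}(y)\,1_{\{|y|<w\}}}{2\bar\psi(\tau,w)},\qquad
\Xi(t,x):=\Pi\int\varkappa\varphi\dd y.
\]
Then $|\varkappa|\le Cw^{-2}$, $\int\varkappa\dd y=0$, and $\varkappa\bar B$ is a probability density. We may replace $\varphi$ by $\varphi-\Psi$ in the definition of $\Xi$. Hence \eqref{trace} and \eqref{window} give
\begin{equation}\label{Xi}
|\Xi|_2\le Cw^{-1/2}a\le Cw^{3/2},\quad|\Xi|_2\le C(aY)^{1/2}\le CwY^{1/2},\quad|\Xi_x|_2\le Cw^{-1/2}Y.
\end{equation}
By Bernstein's inequalities, $|\partial_x^i\Xi|_\infty\le Cw^{1-i}$ and
\[
|\Xi|_4+w|\Xi_x|_4\le C|\Xi|_\infty^{1/2}|\Xi|_2^{1/2}\le CwY^{1/4}.
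\]
For $z=u$ or $z=b$ we have $|z(\cdot,y)|_4\le Cw^{1/2}Y^{3/4}$ by \eqref{trace}. Thus
\begin{equation}\label{zXi}
|z(\cdot,y)\Xi|_2+w|z(\cdot,y)\Xi_x|_2\le Cw^{3/2}Y.
\end{equation}

Equation \eqref{ind} yields
\[
\Xi_t=-\Pi\int\varkappa\bar Bu_2\dd y-\Pi\int\varkappa\,u\cdot\nabla\varphi\dd y+\eta\Pi\int\varkappa\Delta\varphi\dd y+O(\eta)\Xi.
\]
By the second line of \eqref{trace}, the first term differs from $-u_2(\cdot,y)$ by at most $Cd(y)^{1/2}Y$ in $L^2(\mathbb T)$. Since $|\Pi z|_2\le Cw^{-1/2}|z|_1$, the second term has norm at most $Cw^{-3/2}aY\le Cw^{1/2}Y$. The last two have norm at most $C\eta w^{-3/2}Y$. Therefore
\begin{equation}\label{Xit}
|\Xi_t+u_2(\cdot,y)|_2\le Cd(y)^{1/2}Y.
\end{equation}

\emph{Step 2: The moving test function.} Let $\tilde\zeta:=\zeta+\Xi\zeta_y$ and $M:=\int_\Omega\omega\tilde\zeta$. The bound for $M$ follows from $\|\Xi\zeta_y\|\le C$. By \eqref{vort},
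\[
M'=\int_\Omega\omega\big(\Xi_t\zeta_y+u\cdot\nabla\tilde\zeta+\nu\Delta\tilde\zeta\big)-\int_\Omega g\big(\bar B\tilde\zeta_x+b\cdot\nabla\tilde\zeta\big).
\]
For $z=u$ or $z=b$, we write
\[
z\cdot\nabla\tilde\zeta-z_2\zeta_y=z_1(\zeta_x+\Xi\zeta_{xy})+(z_1\Xi_x\zeta_y+z_2\Xi\zeta_{yy}).
\]
The first term on the right has $L^2$ norm at most $C\kappa a/w\le C\kappa w$. By \eqref{zXi}, the second has norm at most $CY/w$. Moreover, \eqref{Xi} and \eqref{Xit} imply
\[
\|\bar B(\tilde\zeta_x-\zeta_x)\|\le C(Y/w+\kappa w),\qquad\|(\Xi_t+u_2)\zeta_y\|\le CY/w.
\]
Lastly, $|\Delta\tilde\zeta|\le Cw^{-2}d^{-1}$, so that $\|\Delta\tilde\zeta\|\le Cw^{-5/2}$. Together with \eqref{Y}, these bounds give \eqref{force}.
\end{proof}

\subsection{Estimate of the reconnected flux}

We first observe that $\Psi$ varies slowly. Let $\tilde\Psi$ be the average of $\varphi$ over $|y|<w^2$. We average \eqref{ind} over this strip. By \eqref{trace}, the transport, nonlinear and resistive terms contribute at most $Cw^2Y$, $CaY$ and $C\eta Y/w$ to each Fourier coefficient. Hence, under \eqref{window},
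\begin{equation}\label{slow}
|\tilde\Psi_k'|\le Cw^2Y,\qquad|\Psi-\tilde\Psi|_2\le wa,\qquad|\partial_x(\Psi-\tilde\Psi)|_2\le CwY.
\end{equation}
In particular, for $t,t'\in I$,
\begin{equation}\label{osc}
|\Psi_k(t)-\Psi_k(t')|\le2w\sup_Ia+Cw^2\int_IY\dd t.
\end{equation}

In what follows, $h_k$ and $\Delta'(k)$ are frozen at the left end of $I$, and $\bar B^\circ$ denotes $\bar B$ at that time. In the sense of distributions, $h_k''-(k^2+V)h_k$ is then a Dirac mass of weight $\Delta'(k)$. Thus \eqref{gdef} gives
\begin{equation}\label{match}
\int g_kh_k\dd y=\Delta'(k)\Psi_k+O(a^2+\eta|I|a).
\end{equation}
We define
\[
\Gamma(t):=\Big(\sum_{k\ne0}\Delta'(k)^2|\Psi_k|^2\Big)^{1/2}.
\]
By Lemma \ref{lemouter} and \eqref{trace}, $\Gamma\le CY$ and $|\Psi_x|_2\le C(\Gamma+a)$.

\begin{pro}\label{proflux}
There are constants $\ep_0,C>0$, locally uniform in $L$, such that \eqref{window}, $|I|=1/w$ and $\|Y\|_{L^2(I)}\le\ep_0w$ together imply
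\begin{equation}\label{flux}
\|\Gamma\|_{L^2(I)}\le Cw^{1/2}\|Y\|_{L^2(I)}.
\end{equation}
\end{pro}

\begin{proof}
By \eqref{trace}, the frequencies $|k|>1/w$ contribute at most $CwY^2$ to $\Gamma^2$. For $0<|k|\le1/w$ put
\[
Y_k:=\|g_k\|+\|\omega_k\|+\big(w^{1/2}+|k|^{-1}\big)Y,\qquad\text{so that}\quad\sum_{0<|k|\le1/w}Y_k^2\le CY^2.
\]

\emph{Step 1: An equation for each mode.} Define
\begin{equation}\label{theta}
\theta_k(y):=\chi\Big(\frac{|y|}w\Big)\chi\Big(\frac{1-|y|}w\Big)\frac{h_k(y)}{\bar B^\circ(y)}.
\end{equation}
By Lemma \ref{lemouter}(3) and $h_k(\pm1)=0$, a fixed multiple of $\zeta:=\theta_ke^{-\ii kx}$ is $|k|$-admissible. The function $h_k-\bar B^\circ\theta_k$ is bounded and supported in a set of measure $O(w)$. Also $\bar B/\bar B^\circ=1+O(w^2)$, since $\eta|I|\le Cw^2$. Setting $v:=\Delta'(k)\tilde\Psi_k$, we infer from \eqref{slow} and \eqref{match} that
\[
\Big|v-\int g_k\bar B\theta_k\dd y\Big|\le Cw^{1/2}Y_k.
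\]
Moreover, $|b_2(\cdot,y)+\Psi_x|_2\le C|y|^{1/2}Y$, and therefore
\[
\Big|\int_\Omega gb_2\zeta_y\Big|\le Cw^{1/2}Y+C\mathcal N,\qquad\mathcal N:=w^{-3/2}Y\Gamma+w^{-1}Y^2.
\]
Lemma \ref{lemforce} now provides a function $M$ such that
\begin{equation}\label{mode}
\Big|v-\frac{M'}{\ii k}\Big|\le Cw^{1/2}Y_k+\frac{C\mathcal N}{|k|},\qquad|M|\le Cw^{-1/2}Y_k,\qquad|v'|\le C|k|w^2Y.
\end{equation}

\emph{Step 2: Averaging in time.} All norms in this step are taken over $I$. Given $0<T\le|I|$, divide $I$ into intervals with lengths in $[T,2T]$. On each of them, integrate the first inequality of \eqref{mode} against a bump function of integral one, and bound the oscillation of $v$ by Poincar\'e's inequality. Squaring and summing over the intervals, we find
\[
\|v\|_{L^2}\le C\Big(w^{1/2}+\frac{w^{-1/2}}{|k|T}\Big)\|Y_k\|_{L^2}+\frac{C\|\mathcal N\|_{L^1}}{|k|T^{1/2}}+CT|k|w^2\|Y\|_{L^2}.
\]
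Write $n:=|k|L$ and $n_*:=\lfloor L/w\rfloor$. We choose
\[
T:=\frac{\lambda_n}{nw},\qquad\lambda_n:=\min\{n,\ n_*/n\}^{1/4}\in[1,n].
\]
Then
\[
\|v\|_{L^2}\le Cw^{1/2}\|Y_k\|_{L^2}+C\Big(\frac w{n\lambda_n}\Big)^{1/2}\|\mathcal N\|_{L^1}+C\lambda_nw\|Y\|_{L^2}.
\]
The point of this choice is that $\sum_{n\le n_*}(n\lambda_n)^{-1}\le C$ and $\sum_{n\le n_*}\lambda_n^2\le2n_*\le C/w$, with no logarithmic loss. Summing over $k$ and using \eqref{slow}, we get
\begin{align*}
\|\Gamma\|_{L^2}&\le Cw^{1/2}\big(\|Y\|_{L^2}+\|\mathcal N\|_{L^1}\big)\\
&\le Cw^{1/2}\|Y\|_{L^2}+Cw^{-1}\|Y\|_{L^2}\big(\|\Gamma\|_{L^2}+w^{1/2}\|Y\|_{L^2}\big).
\end{align*}
This implies \eqref{flux} if $\ep_0$ is small.
\end{proof}

The following consequence is our nonlinear substitute for the variational formula for the growth rate.

\begin{pro}\label{provar}
Assume \eqref{window}, $|I|=1/w$, and $\eta t\le\tau_*$ on $I$. Then
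\begin{equation}\label{var}
\sup_IR^2\le C\frac w\eta\cdot\frac1{|I|}\int_ID\dd t+Cw^2\sup_Ia^2.
\end{equation}
\end{pro}

\begin{proof}
The first term on the right is $Cw^2\|Y\|_{L^2(I)}^2$. If $\|Y\|_{L^2(I)}>\ep_0w$, then \eqref{var} follows from $R\le Ca\le Cw^2$. Otherwise we use \eqref{flux} and the lower bound for $\Delta'$ on $\U$ to get
\[
\min_IR\le w^{1/2}\|R\|_{L^2(I)}\le Cw\|Y\|_{L^2(I)}.
\]
The oscillation of $R$ is controlled by \eqref{osc}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec4}

Let $A:=\sup_{[t_1,t_2]}a\le a_*$ and $\eta t_2\le\tau_*$. By \eqref{E1}, $\E\ge-Ca(t_1)^2-C\tau_*A^2$ on $[t_1,t_2]$. After decreasing $\tau_*$, we deduce from \eqref{E1} and \eqref{E3} that
\begin{equation}\label{basic}
\int_{t_1}^{t_2}D\dd t\le CA^2,\qquad A\le Ca(t_1)+C\sup_{[t_1,t_2]}\min\{R,|\Psi_-|_2\}.
\end{equation}

\subsection{The algebraic upper bound}

Let $A:=\sup_{[0,t]}a$, and suppose for the moment that $A\le a_*$. Where $\psi<0$ we have $cy^2\le\bar\psi\le|\varphi|$. Since $|\varphi^{\rm in}(\cdot,y)|_4\le C\delta$, it follows that
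\[
\|\psi_-(0)\|^2\le C\int\min\{\delta^2,\delta^4y^{-4}\}\dd y\le C\delta^{5/2}.
\]
We multiply the equation in \eqref{psibar} by $\psi_-$ and integrate. The transport term drops out, and $|\bar\psi_\tau|\le C|\varphi|$ on the support of $\psi_-$. Hence $\frac{\dd}{\dd t}\|\psi_-\|\le C\eta\|\Delta\varphi\|$. By \eqref{basic},
\begin{equation}\label{negpart}
\sup_{[0,t]}\|\psi_-\|\le C\delta^{5/4}+C(\eta t)^{1/2}A.
\end{equation}
Next, $\Psi_-\le\psi_-+\bar\psi+|\varphi-\Psi|$ pointwise. Averaging over $|y|<r$ gives
\[
|\Psi_-|_2\le r^{-1/2}\|\psi_-\|+Cr^2+r^{1/2}a.
\]
We take $r^2$ to be a small fixed multiple of $A$, so that the last two terms can be absorbed in \eqref{basic}. As $A\ge\delta$, we obtain from \eqref{negpart}
\[
A\le C\delta+C(\eta t)^{1/2}A^{3/4},\qquad\text{whence}\quad A\le C(\delta+\eta^2t^2).
\]
For small $\iota$ and $\tau_*$ the right side is less than $a_*$. By continuity, \eqref{upper} holds for all $\eta t\le\tau_*$. If $\U$ is empty, then $R=0$, and \eqref{basic} gives $a\le C\delta$.

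\subsection{The exponential upper bound}

Fix an even $\rho_0\in C_c^\infty(-1,1)$ with $\int\rho_0=1$ and $\int y^2\rho_0=0$, and put $\rho:=\ell^{-1}\rho_0(y/\ell)$. Let $k\in\U$. Since $\operatorname{div}u=0$, we have $\|(u_2)_k''\|\le C\|\nabla u\|$. Since also $\bar B=\bar B_y(\tau,0)y+O(y^3)$, Taylor's formula and the moment conditions give
\[
\Big|\int\rho\bar B(u_2)_k\dd y\Big|\le C\ell^{5/2}\|\nabla u\|.
\]
By \eqref{trace}, $|\int\rho\,(u\cdot\nabla\varphi)_k\dd y|\le C\ell^{-1/2}a\|\nabla u\|$. As long as $a\le\ell^3$, equation \eqref{ind} therefore yields
\[
\Big|\frac{\dd}{\dd t}\int\rho\varphi_k\dd y\Big|\le C\ell^{5/2}\|\nabla u\|+C\eta\ell^{-1/2}\|\Delta\varphi\|\le C(\gamma D)^{1/2},
\]
where we used $\ell^5/\nu=\eta/\ell=\gamma$. Moreover $|\Psi_k-\int\rho\varphi_k\dd y|\le C\ell^{1/2}a$. Thus \eqref{basic} implies
\[
A\le Ca(t_1)+C\big(\ell^{1/2}+\gamma^{1/2}(t_2-t_1)^{1/2}\big)A.
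\]
Iterating on intervals whose length is a small multiple of $1/\gamma$, we find a constant $C_2\ge1$ such that
\begin{equation}\label{expupper}
a(t)\le C_2\delta e^{C_2\gamma t}\quad\text{whenever the right side is less than }\ell^3.
\end{equation}
If $\delta\le\ell^4$ and the right side is at least $\ell^3$, then $C_2^4\delta e^{4C_2\gamma t}\ge1\ge a(t)$. This completes the proof of (1).

We shall also need that
\begin{equation}\label{short}
a(t)\le C\delta\quad\text{for }t\le1/\ell.
\end{equation}
For such times $\gamma t\le C\ell\le1$. If $C_2\delta e^{C_2}<\ell^3$, then \eqref{short} follows from \eqref{expupper}. Otherwise it follows from \eqref{upper}, because $\eta^2t^2\le C\ell^4\le C\delta$.

\subsection{The lower bound}

Assume \eqref{cone}. By \eqref{E1} and \eqref{short}, $\E\ge\alpha\delta^2/8$ on $[0,1/\ell]$, provided $\iota$ is small.

Fix $t$ with $\eta t\le\tau_*$, and set $t_0:=t$. As long as $t_j>1/\ell$, choose $w_j\ge\ell$ such that
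\[
w_j^2=\max\Big\{\ell^2,\ \sup_{I_j}a\Big\},\qquad I_j:=[t_j-1/w_j,\ t_j],
\]
and put $t_{j+1}:=t_j-1/w_j$. Such a $w_j$ exists because the right side is continuous, bounded and nonincreasing in $w_j$. By \eqref{upper}, all the $w_j$ are as small as we wish if $\iota$ and $\tau_*$ are small. The construction ends at some $t_n\le1/\ell$, and $\E(t_n)\ge\alpha\delta^2/8$.

Suppose that $\E(t_{j+1})>0$, and write $w:=w_j$ and $A:=\sup_{I_j}a$. By \eqref{E1}, on $I_j$ we have $\E\ge-C\eta A^2/w\ge-Cw^2A^2$. Combining \eqref{E3} with \eqref{var}, and absorbing the terms $Cw^2A^2$, we obtain
\[
\int_{I_j}D\dd t\ge c|I_j|\,\eta A^2/w.
\]
This dominates the error $C|I_j|\eta A^2$ in \eqref{E1}. Since $w\le\ell+\sqrt A$ and $\E(t_j)\le CA^2$, we conclude that $\E(t_j)>\E(t_{j+1})$ and
\[
\E(t_j)-\E(t_{j+1})\ge c\,\eta|I_j|\,\frac{\E(t_j)}{\ell+\E(t_j)^{1/4}}.
\]
The function $\E\mapsto\ell\ln\E+4\E^{1/4}$ is concave, with derivative $(\ell+\E^{1/4})/\E$. Hence it increases by at least $c\eta|I_j|$ across $I_j$. Downward induction on $j$ shows that
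\begin{equation}\label{Elower}
\E(t)\ge\frac{\alpha\delta^2}8,\qquad\ell\ln\frac{8\E(t)}{\alpha\delta^2}+4\E(t)^{1/4}\ge c\eta(t-1/\ell).
\end{equation}
For $t\ge2/\ell$, one of the two terms on the left is at least $c\eta t/4$. For $t\le2/\ell$, the factor $e^{c\gamma t}$ is bounded. As $\E\le Ca^2$, this proves \eqref{lower}. Since $\E>0$, \eqref{E3} gives $R\ge ca$, and (2) is proved.

\subsection{The magnetic island}

Fix $t>0$. Let $n(x):=\|\varphi_y(x,\cdot)\|_{L^2(-1,1)}$, so that $|\Psi|\le n$ and $|n|_2\le a$. For $K_1\ge1$, the complement of the closed set $\mathcal X:=\{n\le K_1a\}$ has measure at most $K_1^{-2}$. Let $\varsigma$ be the oscillation of $\Psi$ on $\mathcal X$, and pick $x_0$ with $n(x_0)\le a$. For $k\ne0$,
\[
|\Psi_k|\le|\Psi-\Psi(x_0)|_1\le\varsigma+2a/K_1.
\]
Since $R\ge ca$, a large fixed $K_1$ gives $\varsigma\ge ca$.

Choose $x_1,x_2\in\mathcal X$ with $\Psi(x_1)-\Psi(x_2)=\varsigma$, and let $\psi_*:=\Psi(x_1)-\varsigma/3$. For small $a$ and all $y$,
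\[
\psi(x_1,y)\ge\Psi(x_1)+cy^2-K_1a|y|^{1/2}\ge\Psi(x_1)-Ca^{4/3}>\psi_*.
\]
On the walls, $\psi\ge c>\psi_*$. For $|y|\le c\sqrt a$ with $c$ small,
\[
\psi(x_2,y)\le\Psi(x_2)+Cy^2+K_1a|y|^{1/2}\le\psi_*-\varsigma/3.
\]
This is (3). In particular, every regular level set of $\psi$ below $\psi_*$ consists of closed, contractible field lines. The proof of Theorem \ref{thm1} is complete.\qed

\section{Proof of Theorem \ref{thm2}}\label{sec5}

Let $k:=1/L$ and $0<\ep<1/10$. It suffices to prove \eqref{law} with $C\ep$ in place of $\ep$. The parameters are chosen in the order $\ep$, $L$, $\sigma$. In this section $C$ is independent of all three, and $C_\ep$ may depend on $\ep$ only. We write $o(1)$ for a quantity that tends to zero as $\sigma\to0$, for fixed $\ep$, $L$ and $\alpha$. Note that $\Delta_1'\to0$ as $L\downarrow k_c^{-1}$.

As $L\downarrow k_c^{-1}$, the wave numbers of modulus at least $2k$ stay away from $k_c$. Hence the constants of Lemma \ref{lemenergy}, other than $\tau_*$, are uniform in $L$. So are those of Lemma \ref{lemforce}, Proposition \ref{proflux} and \eqref{osc}.

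Fix $t$ satisfying \eqref{range}. By \eqref{Elower}, $\E>0$ on $[0,t]$. Also $\Delta'(k)=(1+o(1))\Delta_1'$ on this interval. Thus \eqref{E2} and \eqref{E3} give, on $[0,t]$,
\begin{equation}\label{single}
\frac aC\le s\le Ca,\qquad\E\le(1+o(1))\frac{\Delta_1's^2}4,\qquad\|\nabla(\varphi-\varphi^\U)\|^2\le C\Delta_1's^2.
\end{equation}
By Theorem \ref{thm1} and \eqref{range}, $\sqrt a$ is comparable to $\eta t$ on $[\ep t,t]$, with constants independent of $\sigma$. Moreover, $\ell+\sqrt\delta=o(1)\,\eta t$.

\subsection{The sharp lower bound}

\begin{lem}\label{lemslope}
There is an integer $N=N(\ep)$ such that the following holds if $\Delta_1'$, and then $\sigma$, are small. Let $I\subset[\ep t,t]$ have length $N/w$, where $w^2=\max_Ia$. Then
\begin{equation}\label{slope}
\frac1{|I|}\int_ID\ge(1-C\ep)\,\frac{\eta(\Delta_1')^2\sqrt\beta}{4c_R}\,\max_Is^{3/2}.
\end{equation}
\end{lem}

\begin{proof}
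Note that $\ell/w=o(1)$ and $w=o(1)$. Let $s_*:=\max_Is$ and $\lambda:=(s_*/\beta)^{1/2}$, so that $\lambda$ is comparable to $w$. After a translation in $x$, we have $\Psi_k=s_*/2$ at some time in $I$. Let $\bar Y^2$ be the mean of $Y^2$ on $I$. We may assume that
\begin{equation}\label{Ysmall}
\bar Y\le C\Delta_1'w^{3/2},
\end{equation}
since otherwise \eqref{slope} is true. For small $\Delta_1'$, Proposition \ref{proflux} then applies on each of the $N$ equal parts of $I$. It shows that the mean square of $|\partial_x(\Psi-\varphi^\U|_{y=0})|_2$ on $I$ is at most $Cw\bar Y^2$. By \eqref{osc}, $|\Psi_k-s_*/2|\le CNw^{5/2}$ on $I$. Consequently,
\begin{equation}\label{b2}
\Big(\frac1{|I|}\int_I\big\|d^{-2}(b_2-ks_*\sin kx)\big\|^2\Big)^{1/2}\le C\big(\bar Y/w+Nw\big).
\end{equation}

Take $\varpi$ from Lemma \ref{leminner}. Let $\theta_k$ be given by \eqref{theta} with $\lambda$ in place of $w$, and put
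\[
\zeta:=k^{-1}\theta_k(y)\sin kx+(k\beta\lambda)^{-1}\varpi(kx,y/\lambda).
\]
Then $\zeta/C_\ep$ is $1$-admissible. Consider the remainder
\[
r:=h_k\cos kx-\bar B\zeta_x-ks_*\sin kx\,\zeta_y
\]
in the variables $\sx=kx$, $\sy=y/\lambda$. Replacing $\bar B$ by $\bar B^\circ$ changes $r$ by $O(C_\ep Nw^2)$. Since $ks_*/\lambda=k\beta\lambda$, the resulting function converges pointwise to $\cos\sx-\mathsf X(\varpi_0+\varpi)$ as $\sigma\to0$. It is bounded by $C_\ep(1+|\sy|)^{-2}$, except within distance $2\lambda$ of the walls, where it is $O(\lambda)$. Dominated convergence and \eqref{inf} give
\begin{equation}\label{rem}
\|r\|\le(1+2\ep)(c_R\lambda)^{1/2}\quad\text{on }I.
\end{equation}

By \eqref{match}, $\int_\Omega gh_k\cos kx=(1+o(1))\Delta_1's_*/2$ on $I$. On the other hand,
\[
\int_\Omega gh_k\cos kx=\int_\Omega gr+\int_\Omega g(\bar B\zeta_x+b_2\zeta_y)-\int_\Omega g(b_2-ks_*\sin kx)\zeta_y.
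\]
We integrate this identity against a weight $\varrho\in C_c^\infty(I)$ with $\int\varrho=1$, $0\le\varrho\le(1+\ep)/|I|$ and $|\varrho'|\le C_\ep|I|^{-2}$. For the first term we use \eqref{rem} and $\|g\|\le Y+Cw^2$. For the second we use Lemma \ref{lemforce}, where $|M|\le C_\ep w^{-1/2}Y$. For the third we use \eqref{b2}. In view of \eqref{Ysmall}, the result is
\[
(1-o(1))\frac{\Delta_1's_*}2\le(1+C\ep)(c_R\lambda)^{1/2}\bar Y+C_\ep\big(N^{-1}+\Delta_1'+o(1)\big)w^{1/2}\bar Y.
\]
We choose $N$ large, then $\Delta_1'$ small, and then $\sigma$ small. Squaring gives \eqref{slope}.
\end{proof}

Going backward from $t$ as in Section \ref{sec4}, we cover $[\ep t,t]$ by adjacent intervals of this kind. The uncovered initial piece has length $o(1)t$, because $\eta N/w\le CN\ell^3/w=o(1)\eta t$. Put $\hat s:=2(\E/\Delta_1')^{1/2}$, so that $\hat s\le(1+o(1))s$ by \eqref{single}. The error $C\eta w^4$ in \eqref{E1} is $o(1)$ times the right side of \eqref{slope}. Now $\sqrt{\hat s}$ is a concave function of $\E$, with derivative $(\Delta_1'\hat s^{3/2})^{-1}$. Hence it increases across each interval $I$ by at least
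\[
(1-C\ep)\,\eta|I|\,\Delta_1'\sqrt\beta/(4c_R).
\]
Summation yields
\begin{equation}\label{half}
c_RW(t)\ge(1-C\ep)\Delta_1'\eta t.
\end{equation}

\subsection{The sharp upper bound}

\begin{lem}\label{lemspeed}
There is $\mu=\mu(\ep)\in(0,\ep)$ such that the following holds if $\Delta_1'$, and then $\sigma$, are small. Let $[t_1,t_2]\subset[0,t]$ and $s_*\ge\ep^2s(t)/2$. Suppose that
\[
s(t_1)=s_*\le s\le(1+\mu)s_*=s(t_2)\quad\text{on }[t_1,t_2].
\]
Then
\begin{equation}\label{speed}
\eta(t_2-t_1)\int_{t_1}^{t_2}D\ge(1-C\ep)\,c_R\,(s_*/\beta)^{1/2}(\mu s_*)^2.
\end{equation}
\end{lem}

\begin{proof}
Let $\lambda:=(s_*/\beta)^{1/2}$. We claim that for each fixed $G_1\in C_c^\infty(\mathbb R)$ the difference
\begin{equation}\label{casimir}
\frac1\lambda\int_\Omega G_1\Big(\frac\psi{s_*}\Big)-\iint G_1\Big(\frac{\sy^2}2+\frac s{s_*}\cos\sx\Big)\frac{\dd\sx}{2\pi}\dd\sy
\end{equation}
is as small as we wish on $[t_1,t_2]$, if $\Delta_1'$ and then $\sigma$ are small. Translate in $x$ so that $\Psi_k>0$ at the time considered, and let $K_1$ be large. For $|y|\le K_1\lambda$, \eqref{trace} and \eqref{single} give
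\[
\big|\psi(\cdot,y)-\beta y^2/2-s\cos kx\big|_2\le\big(C\sqrt{\Delta_1'}+o(1)\big)s_*.
\]
For $|y|>K_1\lambda$, the second integrand vanishes, and the first vanishes unless $|\varphi|\ge cy^2$. For fixed $y$, this happens on a set of measure at most $Cs_*^2y^{-4}$. Hence \eqref{casimir} is bounded by a constant depending on $G_1$ times $K_1(\sqrt{\Delta_1'}+o(1))+K_1^{-3}$. The claim follows.

Take $G$ from Lemma \ref{leminner}, and set $\mathcal C:=\lambda^{-1}\int_\Omega G(\psi/s_*)$. We apply the claim to $G$ and to $(G')^2$. If $\mu$ is small, then \eqref{sup} and Taylor's formula give
\[
\mathcal C(t_2)-\mathcal C(t_1)\ge(1-2\ep)\mu\sqrt{c_R},\qquad\|G'(\psi/s_*)\|\le(1+\ep)\lambda^{1/2}\ \text{ on }[t_1,t_2].
\]
On the other hand, \eqref{psibar} shows that
\[
\mathcal C'=\frac\eta{\lambda s_*}\int_\Omega G'(\psi/s_*)(\Delta\varphi+\bar\psi_\tau).
\]
Where $G'(\psi/s_*)\neq0$, we have $|\bar\psi_\tau|\le C\bar\psi\le C_\ep s_*+C|\varphi|$. Hence the term containing $\bar\psi_\tau$ contributes at most $C_\ep\lambda^{-1/2}\eta t$ to $\mathcal C(t_2)-\mathcal C(t_1)$. This is $o(1)$, because $\eta t/\lambda$ is bounded as $\sigma\to0$. By the Cauchy--Schwarz inequality,
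\[
(1-3\ep)\mu\sqrt{c_R}\le\frac{1+\ep}{\lambda^{1/2}s_*}\Big(\eta(t_2-t_1)\int_{t_1}^{t_2}D\Big)^{1/2},
\]
which is \eqref{speed}.
\end{proof}

Define $s_j:=(1+\mu)^{-j}s(t)$ for $0\le j\le n$, where $n$ is the first index with $s_n\le\ep^2s_0$. For small $\sigma$ we have $s(0)\le C\delta<s_n$. For $1\le j\le n$, let $I_j$ be the interval that ends when $s$ first reaches $s_{j-1}$, and begins at the last earlier time at which $s=s_j$. These intervals have disjoint interiors, and $I_{j+1}$ precedes $I_j$. Put $D_j:=\int_{I_j}D$. Lemma \ref{lemspeed} gives
\begin{equation}\label{sum1}
\begin{aligned}
\sum_{j=1}^n\big(\eta|I_j|D_j\big)^{1/2}s_j^{-3/4}
&\ge(1-C\ep)\,c_R^{1/2}\beta^{-1/4}\sum_{j=1}^n\frac{s_{j-1}-s_j}{\sqrt{s_j}}\\
&\ge(1-C\ep)\,2c_R^{1/2}\beta^{-1/4}\sqrt{s_0}.
\end{aligned}
\end{equation}
We integrate \eqref{E1} from $0$ to the end of $I_j$. Using \eqref{single} and $\E(0)>0$, we obtain
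\[
\sum_{i\ge j}D_i\le(1+C\ep)\Delta_1's_j^2/4.
\]
Summation by parts then shows that
\begin{equation}\label{sum2}
\sum_{j=1}^nD_js_j^{-3/2}\le(1+C\ep)\frac{\Delta_1'}4\Big(\sqrt{s_0}+\frac32\int_0^{s_0}\frac{\dd s}{\sqrt s}\Big)=(1+C\ep)\Delta_1'\sqrt{s_0}.
\end{equation}
Since $\sum|I_j|\le t$, the Cauchy--Schwarz inequality, \eqref{sum1} and \eqref{sum2} imply
\[
c_RW(t)=4c_R\sqrt{s_0/\beta}\le(1+C\ep)\Delta_1'\eta t.
\]
Together with \eqref{half}, this proves Theorem \ref{thm2}.\qed

\end{document}
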